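\documentclass{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\RO}{\mathrm{O}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSpin}{\mathrm{GSpin}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\As}{\mathrm{As}}
\newcommand{\St}{\mathrm{St}}
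\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\cay}{cay}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\bs}{\backslash}

\title{A relative local Langlands correspondence\\ for Galois pairs of odd orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E/F$ be a quadratic extension of $p$-adic fields and $G=\SO_{2n+1}$. To each tempered $L$-parameter of $G(F)$ we attach canonical Galois periods on its base change packet. They are characterized by an identity between their spherical characters and a relative character of $\GL_{2n}$. For discrete series they give a basis of the space of Galois periods, orthogonal on each pure inner form. This parametrizes the periods by the fibres of base change, as asked by Prasad.
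\end{abstract}

\section{Main results}

Let $E=F(\delta)$ be a quadratic extension of $p$-adic fields, with $p$ arbitrary and $\delta^2=d\in F$. A bar denotes Galois conjugation, and $\eta$ is the quadratic character of $F^\times$ attached to $E$. Let $V$ be a split quadratic space over $F$ of dimension $2n+1\geq3$, and $G=\SO(V)$. Its two pure inner forms $G_+=G$ and $G_-$ become isomorphic over $E$. Let $\omega$ be the composite of $\eta$ with the spinor norm of $G_\pm(F)$. A {\em Galois period} of an irreducible representation $\pi$ of $G(E)$ is an element of $\Hom_{G_\pm(F)}(\pi,\omega)$.

For general Galois pairs and odd $p$, Zhang \cite{zh} proved that spherical characters of inequivalent supercuspidal representations are orthogonal on the elliptic set. A single representation can, however, have many independent periods. Prasad \cite{pr} conjectured that they are counted by the extensions of the $L$-parameter from $E$ to $F$, and he raised the problem of actually parametrizing them by these extensions. We will show that spherical characters provide such a parametrization.

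We first fix notation. A tempered parameter $\varphi$ of $G(E)$ is a $2n$-dimensional symplectic representation of $W_E\times\SL_2(\BC)$ which is bounded on $W_E$. Let $C_\varphi$ be its centralizer in $\Sp_{2n}(\BC)$. The members $\pi(\varphi,\rho)$ of the packet $\CL_\varphi$ are indexed by the characters $\rho$ of $\pi_0(C_\varphi)$ trivial on $-1$ \cite{ar}. Let $\CF(\varphi)$ be the set of classes of parameters $\psi$ of $G(F)$ whose restriction $\psi_E$ is $\varphi$.

The two forms $G_\pm$ are best treated together. Let $*$ be the main anti-involution of the even Clifford algebra of $V$, $\tr$ its reduced trace, and $\nu(x)=xx^*$. Define $F$-varieties by
$$X(F)=\{x\in G(E):x\bar x=1\},\qquad
\tilde X(F)=\{x\in\GSpin(V)(E):\bar x=x^*\}.$$
Then $\tilde X\to X$ is a $\mathbb G_m$-torsor. Let $\CS$ be the space of smooth functions $h$ on $\tilde X(F)$, compactly supported modulo $F^\times$, such that $h(\lambda x)=\eta(\lambda)h(x)$. The action $x\mapsto gx\bar g^*$ makes $\CS$ a representation of $G(E)$.

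A point $x\in X(F)$ defines the $F$-form $V_x=\{v\in V_E:x\bar v=v\}$. The ratio of the Hasse invariants of $V_x$ and $V$ is $e(x)=\eta(\nu(x))$, computed on any lift of $x$. Its level sets $X^\pm$ are the two $G(E)$-orbits, with stabilizers $G_\pm(F)$. Thus $\CS=\CS^+\oplus\CS^-$, where $\CS^\pm$ is compactly induced from $\omega$. We also write $e$ for multiplication by $e$ on $\CS$. Irreducible representations of $G(E)$ are self-dual, so Frobenius reciprocity gives
$$M(\pi):=\Hom_{G(E)}(\CS,\pi)=M^+(\pi)\oplus M^-(\pi),\qquad
M^\pm(\pi)\simeq\Hom_{G_\pm(F)}(\pi,\omega).$$
These spaces are finite dimensional (see \cite{bp1}). For $\pi$ unitary, the {\em spherical character} of $\ell=\ell^++\ell^-\in M(\pi)$ is the linear form on $\CS\otimes\CS$ given by
$$\Phi_\ell(h\otimes\overline{h'})=\pair{\ell(h),\ell(h')}.$$
On $X^+\times X^+$ this is the usual spherical character, written as an invariant distribution in two variables.

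Next we turn to $\GL_{2n}$. Let $Y$ be the variety of invertible Hermitian matrices $y=Q+\delta A$ of size $2n$, with $Q$ symmetric and $A$ alternating. The group $\GL_{2n}(E)$ acts by $gy\,{}^t\bar g$. The following is known; see \cite[Theorem 12.4]{flo} or \cite[\S3.4]{bp2} for the first part, and \cite{fl2,ma} for the second.

\begin{thm}[Feigon--Lapid--Offen; Flicker, Matringe]\label{thm. known}
Let $\psi$ be a tempered parameter of $G(F)$, $\tau$ the representation of $\GL_{2n}(F)$ with parameter $\psi$, and $\tau_E$ its base change.
\begin{enumerate}
\item There is a nonzero equivariant map $\alpha_\tau:C_c^\infty(Y(F))\to\tau_E$, unique up to a scalar, whose composite with a Whittaker functional corresponds to the Bessel distribution of $\tau$ under the Jacquet--Ye transfer.
\item The space $\Hom_{\GL_{2n}(F)}(\tau_E,\eta\circ\det)$ is a line $\BC\beta$.
\end{enumerate}
\end{thm}

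Put $I_\psi=\beta\circ\alpha_\tau$. This distribution on $Y(F)$ is defined up to a scalar. It depends on $\psi$, and not only on $\psi_E$.

Let $\fc$ be the affine space of monic polynomials with $t^{2n}P(1/t)=P(t)$. We map $X\times X$ and $Y$ to $\fc$ by
$$\det(t-x'x^{-1}\mid V_E)=(t-1)P(t),\qquad \det(t+y^{-1}\bar y)=P(t).$$
The formula for the spin character and a direct computation give, respectively,
\begin{equation}\label{equ. squares}
\tr(x^*x')^2=\nu(x)\nu(x')P(-1),\qquad (4d)^n\Pf(A)^2=\det(y)P(-1).
\end{equation}
Give $X(F)$ and $Y(F)$ the measures defined by invariant volume forms. For $f\in\CS\otimes\CS$ and $f'\in C_c^\infty(Y(F))$, let $[f]$ and $[f']$ be the direct images on $\fc(F)$ of the measures
$$\eta(\tr(x^*x'))f(x,x')\ \d x\ \d x',\qquad \eta(\Pf A)f'(y)\ \d y.$$
Their densities are the stable orbital integrals of $f$ and $f'$. We say that $f$ and $f'$ {\em match} if $[f]=[f']$. Every $f$ and every $f'$ has a match (Lemma \ref{lem. transfer}).

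\begin{thm}\label{thm. character}
Let $\psi$ be a tempered parameter of $G(F)$ and $\varphi=\psi_E$. There are elements $\ell_{\pi,\psi}\in M(\pi)$ for $\pi\in\CL_\varphi$, not all zero, and a constant $c\neq0$, such that
$$\sum_{\pi\in\CL_\varphi}\Phi_{\ell_{\pi,\psi}}(f)=c\,I_\psi(f')$$
whenever $f$ and $f'$ match. This identity determines the subspaces $\BC\ell_{\pi,\psi}$. In particular, the left side is stable, that is, it depends only on $[f]$.
\end{thm}

Suppose now that $\varphi$ is discrete, so that it is a sum of distinct irreducible symplectic representations. If $\CF(\varphi)\neq\emptyset$, let $a$ be the number of summands fixed by Galois conjugation and $b$ the number of exchanged pairs. Each fixed summand has two extensions, which differ by $\eta$, and each pair has one. Hence $\abs{\CF(\varphi)}=2^a$. The subgroup $C_\psi\simeq\{\pm1\}^{a+b}$ of $C_\varphi\simeq\{\pm1\}^{a+2b}$ is the same for all $\psi\in\CF(\varphi)$.

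For $\pi\in\CL_\varphi$, every element of $M^\pm(\pi)$ extends to the $L^2$-completion of $\CS^\pm$ \cite{bp1}. So $M^\pm(\pi)$ has an inner product, defined by $\ell_1\ell_2^*=\pair{\ell_1,\ell_2}\,\mathrm{id}_\pi$.

\begin{thm}\label{thm. basis}
Let $\pi=\pi(\varphi,\rho)$ be a discrete series representation of $G(E)$.
\begin{enumerate}
\item If $\CF(\varphi)$ is empty, or if $\rho$ is nontrivial on $C_\psi$, then $M(\pi)=0$.
\item Otherwise $(\ell_{\pi,\psi})_{\psi\in\CF(\varphi)}$ is a basis of $M(\pi)$.
\item For $\epsilon=\pm$, the periods $\ell^\epsilon_{\pi,\psi}$ and $\ell^\epsilon_{\pi,\psi'}$ are proportional if $\psi'\in\{\psi,\psi\otimes\eta\}$, and orthogonal otherwise.
\end{enumerate}
\end{thm}

Theorems \ref{thm. character} and \ref{thm. basis} are a relative counterpart of Arthur's characterization of $L$-packets by twisted characters of $\GL_{2n}$. We do not claim that the $\ell_{\pi,\psi}$ span $M(\pi)$ when $\varphi$ is not discrete. Taking dimensions gives Prasad's multiplicity formula for discrete series.

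\begin{cor}
In case 2 of Theorem \ref{thm. basis}, $\dim M(\pi)=\abs{\CF(\varphi)}$. If $a\geq1$, each of the spaces $\Hom_{G_\pm(F)}(\pi,\omega)$ is the orthogonal sum of $2^{a-1}$ canonical lines, indexed by the extensions of $\varphi$ up to twist by $\eta$.
\end{cor}

The closest earlier result is due to Beuzart-Plessis and Wan \cite{bw}. They proved that a distinguished discrete packet has a distinguished transfer to $\GL_{2n}(E)$, and computed the sum of the multiplicities over the packet when $b=0$. Multiplicities in rank two were studied by Lu \cite{lu}. The model for our labelling of periods is the case of $(\GL_N(E),\mathrm U_N)$ in \cite{flo}.

The proof compares two relative trace formulas. The idea that periods on a classical group should be compared with a pair of periods on a general linear group is due to Getz and Wambach \cite{gw}, who carried it out globally for unitary groups. Our reduction to Lie algebras follows the split case \cite{bww,wa2}, and our use of Poincar\'e series follows \cite[\S16.3]{sv}. Inserting endoscopic identities into an integral formula for multiplicities is Waldspurger's method for the Gross--Prasad conjecture, used also in \cite{bw}. We rely on \cite{ar}, whose remaining prerequisites are supplied by \cite{agikms,hd}.

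\section{Proof of Theorem \ref{thm. character}}

\begin{lem}\label{lem. I}
\begin{enumerate}
\item The $I_\psi$ with $\psi\in\CF(\varphi)$ are linearly independent.
\item $I_{\psi\otimes\eta}$ is proportional to $f'\mapsto I_\psi(\eta(\det)f')$.
\item A nonzero multiple of $I_\psi$ is real on real functions.
\item Suitably normalized, $I_\psi$ varies continuously when the inducing data of $\psi$ are twisted by unitary unramified characters.
\end{enumerate}
\end{lem}

\begin{proof}
The Jacquet--Ye transfer exists in both directions \cite{ja}, and Bessel distributions of distinct representations are linearly independent. So the maps $\alpha_\tau$ are linearly independent, and their direct sum is onto $\tau_E^{\CF(\varphi)}$. This gives (1).

The transfer commutes, up to a sign, with multiplication by $\eta\circ\det$, which gives (2). Its transfer factor is a sign, so it also commutes with complex conjugation followed by the action of $\mathrm{diag}(1,-1,1,\ldots)$; both operations invert the generic character. Hence the complex conjugate of $\alpha_\tau$ is proportional to $\alpha_{\tau^\vee}$. As $\tau^\vee\simeq\tau$ and $\beta$ is unique, (3) follows.

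For (4), use Whittaker models. The values of the function $\alpha_\tau(f')$ are values of the Bessel distribution of $\tau$, hence continuous in $\tau$. The form $\beta$ is an integral over the mirabolic subgroup, which converges uniformly in tempered families \cite[\S2]{bp3}.
\end{proof}

We now describe the fibres over $\fc$. In this description $E=F[\delta]$ may be split. Put $\cay(Z)=(1+\delta Z)(1-\delta Z)^{-1}$. Suppose that $P=P^+P^-$, where $P^+$ and $P^-$ are coprime monic reciprocal polynomials of degrees $2l$ and $2m$, with $P^+(-1)$ and $P^-(1)$ invertible.

If $(x,x')$ lies over $P$, then $\gamma=x'x^{-1}$ is an isometry of $V_x\otimes E$ which is inverted by the conjugation attached to $V_x$. The kernels of $(\gamma-1)P^+(\gamma)$ and $P^-(\gamma)$ are therefore defined over $F$, and
\begin{equation}\label{equ. cayley X}
V_x=V^+\perp V^-,\qquad \gamma=\cay(Z^+)\oplus-\cay(Z^-),\qquad Z^\pm\in\fso(V^\pm),
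\end{equation}
with $\dim V^+=2l+1$ and $\dim V^-=2m$.

If $y$ lies over $P$, then $\gamma=-y^{-1}\bar y$ preserves the bilinear form $y$, and $\bar\gamma=\gamma^{-1}$. In the same way $F^{2n}=W^+\oplus W^-$, orthogonally for $Q$ and $A$. Since $1+\gamma=2\delta y^{-1}A$ and $1-\gamma=2y^{-1}Q$, the form $A$ is nondegenerate on $W^+$ and $Q$ is nondegenerate on $W^-$. Again $\gamma=\cay(Z^+)\oplus-\cay(Z^-)$, now with
\begin{equation}\label{equ. cayley Y}
Z^+=-d^{-1}A^{-1}Q\in\fsp(W^+,A),\qquad Z^-=-Q^{-1}A\in\fso(W^-,Q).
\end{equation}
Both constructions are reversible. In both, $P^\pm$ corresponds by the same rule to the characteristic polynomial of $Z^\pm$, which we divide by $t$ in the odd orthogonal case.

For $\mathfrak g=\fsp_{2l}$ or $\fso(V^+)$, let $\CD(\mathfrak g)$ be the space of direct images, under this characteristic polynomial, of smooth compactly supported measures on $\mathfrak g(F)$. By the Weyl integration formula, transfer between inner forms \cite{wa1} and nonstandard endoscopy (\cite{ng}, \cite[\S\S1.8, 4.10]{wa2}; see \cite[\S8.2]{li}) say the following.
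\begin{enumerate}
\item[(W1)] $\CD(\fso(V^+))\subset\CD(\fsp_{2l})$, with equality if $V^+$ is split.
\item[(W2)] Let $\CO$ be the ring of integers of $F$. If $F$ is unramified over $\mathbb Q_p$ and $p$ is large, the Haar probability measures of $\fso_{2l+1}(\CO)$ and $\fsp_{2l}(\CO)$ have the same direct image.
\end{enumerate}

\begin{lem}\label{lem. transfer}
The measures $[f]$ and the measures $[f']$ form the same space.
\end{lem}

\begin{proof}
The assertion is local on $\fc(F)$. Factor a given $P_0$ as above, with $P_0^-=(t+1)^{2m}$. Multiplication identifies a product $U^+\times U^-$ of small compact open neighbourhoods of $P_0^\pm$ with a neighbourhood of $P_0$. Let $\mathfrak u^\pm$ be the inverse image of $U^\pm$ in the relevant Lie algebra. The parts of $X\times X$ and $Y$ lying over $U^+\times U^-$ are disjoint unions of images of submersions from
$$G(E)\times\mathfrak u^+\times\mathfrak u^-\qquad\text{and}\qquad
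\GL_{2n}(F)\times\mathfrak u^+\times\mathfrak u^-.$$
For $Y$ the pieces are indexed by all quadratic spaces $V^-$ of dimension $2m$. For $X\times X$ they are indexed by all pairs $(V^+,V^-)$ whose sum has the discriminant of $V$, because both spaces of that discriminant occur as a $V_x$. In particular every $V^-$ occurs together with a split $V^+$.

On each piece the transfer factor is $\eta(\Pf Z^-)$ times a locally constant function, where $Z^-$ is viewed as an alternating form on $V^-$. This is clear for $Y$. For $X\times X$, choose local sections of $\tilde X\to X$. By (\ref{equ. squares}), $\tr(x^*x')^2$ is $\Pf(Z^-)^2$ times an invertible analytic function. By unique factorization of analytic germs, the same holds without the squares.

Let $\CD^-$ be the span, over all $V^-$, of the direct images of smooth compactly supported measures on $\mathfrak u^-$ multiplied by $\eta(\Pf Z^-)$. By (W1), both of our spaces restrict on $U^+\times U^-$ to $\CD(\fsp_{2l})|_{U^+}\otimes\CD^-$.
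\end{proof}

For the next lemma assume that (W2) applies, that $2d\in\CO^\times$, and that $V$ has a self-dual lattice. The algebra $E$ may be split. Put $\CO_r=\CO/\varpi^r$, with $\varpi$ a uniformizer. Let $h^0\in\CS$ be supported on $F^\times\tilde X(\CO)$ and equal to $1$ on $\tilde X(\CO)$. Give $X(\CO)^2$ and $Y(\CO)$ the masses $\abs{X(\CO_1)}^2/\abs{G(\CO_1[\delta])}$ and $\abs{Y(\CO_1)}/\abs{\GL_{2n}(\CO_1)}$.

\begin{lem}\label{lem. fundamental}
The functions $h^0\otimes h^0$ and $1_{Y(\CO)}$ match.
\end{lem}

\begin{proof}
By (\ref{equ. squares}), both transfer factors equal $\eta(\varpi)^{\mathrm{val}(P(-1))/2}$ at integral points. By Lang's theorem, $X(\CO_r)=G(\CO_r[\delta])/G(\CO_r)$. So it suffices to show, for all $r$ and $P\in\fc(\CO_r)$, that
$$\frac{\#\{x'\in X(\CO_r):(1,x')\mapsto P\}}{\abs{G(\CO_r)}}
=\frac{\#\{y\in Y(\CO_r):y\mapsto P\}}{\abs{\GL_{2n}(\CO_r)}}.$$
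Factor $P$ by Hensel's lemma, with $P^-\equiv(t+1)^{2m}$ modulo $\varpi$. The descriptions (\ref{equ. cayley X}) and (\ref{equ. cayley Y}) remain valid over $\CO_r$. For a classical group $H$, let $N^\pm(H)$ be the number of elements of its Lie algebra over $\CO_r$ which correspond to $P^\pm$, divided by $\abs{H(\CO_r)}$. The right side is
$$N^+(\Sp_{2l})\sum_{V^-}N^-(\RO(V^-)),$$
summed over the classes of unimodular quadratic modules of rank $2m$. On the left side, each $V^-$ determines $V^+$, and $\SO(V^+)$ is split. By Witt's theorem the left side is
$$2\sum_{V^-}N^+(\RO(V^+))N^-(\RO(V^-))=N^+(\SO_{2l+1})\sum_{V^-}N^-(\RO(V^-)).$$
Now apply (W2).
\end{proof}

We pass to a global situation. Choose a totally real field $k$ of even degree, a totally real quadratic extension $k'=k(\delta)$, and a place $v_0$ at which $k'/k$ becomes $E/F$. As the degree is even, there is a totally definite quadratic space over $k$ of dimension $2n+1$ which is split at all finite places. Rescaling $V$ or $\delta$ does not affect the theorems, so we keep the letters $V,G,X,Y$ for the global objects. Let $\BA$ and $\BA'$ be the adele rings of $k$ and $k'$. A place is called split if it splits in $k'$; at such a place $e=1$.

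Fix two finite split places $u$ and $u'$, and a supercuspidal representation $\tau'$ of $\GL_{2n}(k_{u'})$ with symplectic parameter. The corresponding packet of $G(k_{u'})$ consists of one supercuspidal representation $\sigma'$, which lies in no other Arthur packet \cite{ar,mo}. We use the following results.

\begin{enumerate}
\item[(A1)] Over $k$ or $k'$, consider the automorphic representations of $G$ with component $\sigma'$ at a given place over $u'$. They are the members of the global packets attached to the cuspidal representations of $\GL_{2n}$ of symplectic type which have component $\tau'$ at that place and discrete parameters at infinity. Each occurs with multiplicity one \cite{ar,ta}, and all local parameters are tempered \cite{ca}.

\item[(A2)] At a split place, $X=G$ and $Y$ is the twisted space of bilinear forms. We push $f$ forward to $G$ by $x'x^{-1}$. The twisted Weyl discriminant is proportional to that of $G$ and the transfer factor is $1$ \cite{wa3}. So, up to a constant, our matching is twisted endoscopic transfer. On matching functions, the stable character of a tempered parameter is therefore a nonzero multiple of its twisted character \cite[Theorem 2.2.1]{ar}. For the compact real group we use this only over the elliptic regular set. At almost all split places the Satake homomorphism gives matching spherical functions \cite{lmw}; the constant is then $1$ by Lemma \ref{lem. fundamental}.

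\item[(A3)] Let $\Pi$ be a cuspidal representation of $\GL_{2n}(\BA')$, and put $\Theta'_{f'}(g)=\sum_{y\in Y(k)}f'(g^{-1}\cdot y)$. The projection of $\Theta'_{f'}$ to $\Pi$ vanishes unless $\Pi$ is the base change of some $\tau$. For self-dual $\tau$ it is a fixed nonzero multiple of
$$\textstyle\bigotimes_v\alpha_{\tau_v}(f'_v)+\bigotimes_v\alpha_{\tau_v}(\eta_v(\det)f'_v).$$
This is the factorization of unitary periods \cite[Theorem 10.2]{flo}, summed over $Y(k)$ using the Hasse principle for Hermitian forms. The $\eta$-twisted period of $\Pi$ over $\GL_{2n}(\BA)$ is nonzero exactly when $L(s,\Pi,\As\otimes\eta)$ has a pole at $s=1$, and it is then $\bigotimes_v\beta_v$ \cite{fl1}. The distribution $I_v=\beta_v\circ\alpha_{\tau_v}$ is a nonzero multiple of the twisted character for split $v$, and $I_v(1_{Y(\CO_v)})=1$ for almost all $v$.
\end{enumerate}

Choose local measures on $G(k'_v)$ and $\GL_{2n}(k_v)$ from rational volume forms, rescaled so that almost all integral subgroups have volume $1$. Rescale the measures on $X\times X$ and on $Y$ by the same respective factors. This agrees with the normalization in Lemma \ref{lem. fundamental} almost everywhere. Define
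\begin{align*}
J(f)&=\int_{G(k')\bs G(\BA')}\ \sum_{x,x'\in X(k)}f(g^{-1}\cdot x,g^{-1}\cdot x')\ \d g,\\
I(f')&=\int_{\GL_{2n}(k)\bs\GL_{2n}(\BA)}\Theta'_{f'}(g)\,\eta(\det g)\ \d g,
\end{align*}
where $f$ is evaluated on rational lifts to $\tilde X$. Put $e_1(x,x')=e(x)$.

\begin{lem}\label{lem. geometric}
Let $f,f',f''$ be factorizable and almost everywhere as in Lemma \ref{lem. fundamental}. Suppose that $f'_v$ matches $f_v$ and $f''_v$ matches $e_1f_v$ for all $v$. Suppose also that $f_u$ and $f'_u=f''_u$ are supported over irreducible polynomials, and that over each such polynomial $f'_u$ has the same integral on all orbits. Then
$$J(f)=I(f')+I(f'').$$
\end{lem}

\begin{proof}
Only finitely many $P\in\fc(k)$ contribute, and they are irreducible over $k_u$. Fix one, and apply (\ref{equ. cayley X}) and (\ref{equ. cayley Y}) with $P^-=1$. Let $R$ be the quotient of $k[t]$ by the corresponding polynomial of $Z^+$, and $R_0$ the subalgebra fixed by $t\mapsto-t$. Both $R$ and $R_u$ are fields. On either side the stabilizer is the norm one torus $T$ of $R/R_0$, which is anisotropic.

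The pairs consisting of a symplectic space and a $Z^+$ over $P$ are given by the trace forms $\tr_{R/k}(\lambda tr\bar r')$ on $R$. They are classified by $\lambda\in R_0^\times/N(R^\times)$. The same group classifies the orthogonal pairs: here the space is $V_\lambda$, the sum of $(R,\tr_{R/k}(\lambda r\bar r'))$ and a line chosen to give the discriminant of $V$. The orbits in $X\times X$ correspond to those $\lambda$ for which $V_\lambda$ becomes isomorphic to $V$ over $k'$. All this also holds locally.

Let $\sgn_v$ be the product of the norm residue characters of $R/R_0$ above $v$. By class field theory, an adelic class $(\lambda_v)$ comes from a global class if and only if $\prod_v\sgn_v(\lambda_v)=1$, and the global class is then unique. The Hasse invariants of $V_{\lambda_v}$ and $V_1$ at $v$ differ by $\sgn_v(\lambda_v)$. By the product formula for $V_1$ and $V$ and the Hasse--Minkowski theorem, the rational orbits in $X\times X$ over $P$ thus correspond bijectively to the adelic orbits with $\prod_ve(x_v)=1$.

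The density $[f_v](P)$ is the sum of the local orbital integrals, weighted by the transfer factor, for the measure on $T(k_v)$ given by a rational volume form. The same holds for $[f'_v](P)$. Transfer factors have product $1$ at rational points, and the choice of rational form is immaterial by the product formula. With the usual convergence factors for $T$, the contribution of $P$ to $J(f)$ is therefore
$$\tfrac12\vol(T(k)\bs T(\BA))\Big(\prod_v[f_v](P)+\prod_v[e_1f_v](P)\Big).$$
The contribution to $I(f')$ has the same shape, with $\prod_v[f'_v](P)$ as first product. In the second product the local orbits are weighted by $\sgn_v$, and the factor at $u$ vanishes by hypothesis. The same applies to $I(f'')$, and the lemma follows.
\end{proof}

Let $\CA$ be the set of cuspidal representations $\Pi$ of $\GL_{2n}(\BA')$ of symplectic type, with discrete parameters at infinity, such that the two components above any split place are isomorphic, and are Steinberg at $u$, equal to $\tau'$ at $u'$, and unramified at the other finite split places. Write $\CH_\varphi=\bigoplus_{\pi\in\CL_\varphi}\pi$. The packet of an unramified parameter is a singleton, because centralizers of semisimple elements of $\Sp_{2n}(\BC)$ are connected. So at a split place $v$ the packet of $\Pi\in\CA$ is a single representation $\sigma_v\otimes\sigma_v$.

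Put $\Theta_h(g)=\sum_{x\in X(k)}h(g^{-1}\cdot x)$. By (A1), the projection of $\Theta_h$ to the packet of $\Pi$ is the tensor product of the maps $h_v\mapsto\sigma_v(h_v)$ at the split places with an equivariant map
$$\Lambda_\Pi:\bigotimes_{v\text{ nonsplit}}\CS_v\longrightarrow\bigotimes_{v\text{ nonsplit}}\CH_{\varphi_v}$$
between restricted tensor products. Below, $\Sigma$ is any sufficiently large finite set of nonsplit places, and we insert $h^0$ at the nonsplit places outside $\Sigma$.

\begin{lem}\label{lem. spectral}
Let $\Pi\in\CA$. Then $\Lambda_\Pi=0$ unless $\Pi$ is the base change of a representation $\tau$ of symplectic type. In that case $I_v(f')$ depends only on $[f']$ for every nonsplit $v$. Define $S_v(h,h')=I_v(f')$ for any $f'$ matching $h\otimes\overline{h'}$. Then there is $c_0\neq0$ with
\begin{equation}\label{equ. spectral}
\pair{\Lambda_\Pi(\otimes h_v),\Lambda_\Pi(\otimes h'_v)}
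=c_0\sum_{i,j\in\{0,1\}}\ \prod_{v\in\Sigma}S_v(e^ih_v,e^jh'_v).
\end{equation}
\end{lem}

\begin{proof}
We first fix matching functions $f_v$ and $f'_v=f''_v$, with $\tr\sigma_v(f_v)\neq0$, on a large finite set of split places.
\begin{itemize}
\item At $u$, take a small compact open set of irreducible polynomials. Choose $f'_u$ so that each of the two families of orbits contributes its characteristic function to $[f'_u]$. Such an $f'_u$ and a matching $f_u$ exist because the maps to $\fc$ are submersive there. The Steinberg character is a nonzero constant on this set.
\item At real places use functions supported over the elliptic regular set.
\item At $u'$ use matrix coefficients of $\sigma'$ and $\tau'$ with nonzero trace and twisted trace. After scaling they match, by (A2) and the density of stable tempered characters.
\item At the remaining places use (A2).
\end{itemize}

Now $\Theta'_{f'}$ is cuspidal. Both sides of Lemma \ref{lem. geometric} become absolutely convergent sums over cuspidal representations of $\GL_{2n}(\BA')$; on the left side this uses (A1). The representations that contribute are self-dual and have isomorphic components above each split place. They are therefore separated by their Hecke eigenvalues at almost all split places \cite{ra}. Varying the spherical functions at these places by (A2), and using linear independence of characters, we get an equality of the $\Pi$-terms:
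\begin{equation}\label{equ. separated}
J_\Pi(f)=I_\Pi(f')+I_\Pi(f'').
\end{equation}
By Lemma \ref{lem. transfer}, either $f_v$ or $f'_v$ can be prescribed arbitrarily for $v\in\Sigma$.

Suppose $\Lambda_\Pi\neq0$. Then $I_\Pi\neq0$. By (A3), $\Pi$ is the base change of some $\tau$, and the partial $L$-functions
\begin{align*}
L(s,\Pi,\As\otimes\eta)&=L(s,\tau,\wedge^2)L(s,\tau,\Sym^2\otimes\eta),\\
L(s,\Pi,\wedge^2)&=L(s,\tau,\wedge^2)L(s,\tau,\wedge^2\otimes\eta)
\end{align*}
both have a pole at $s=1$. Since $L(s,\tau\times\tau\otimes\eta)$ cannot have a double pole, $L(s,\tau,\wedge^2)$ has a pole. So $\tau$ is of symplectic type.

Now let $\Pi$ be the base change of any such $\tau$. The local parameters of $\tau$ are symplectic \cite[Theorem 1.4.2]{ar} and tempered. By (A2) and (A3), $I_\Pi(f')$ is a nonzero multiple of
\begin{equation}\label{equ. two terms}
\prod_{v\in\Sigma}I_v(f'_v)+\prod_{v\in\Sigma}I_v(\eta_v(\det)f'_v).
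\end{equation}
As $\Pi$ is cuspidal, $\tau\not\simeq\tau\otimes\eta$. Hence $\tau_w\not\simeq\tau_w\otimes\eta_w$ at infinitely many places $w$, all nonsplit. Call these places {\em good}. At a good place, Lemma \ref{lem. I} provides $f'_w$ which kills the second product in (\ref{equ. two terms}) but not the first. Given $v$ and $f'_v$ with $[f'_v]=0$, use such a function at a good place $w\neq v$, and take $f_v=0$ and $f''_v=0$. Then (\ref{equ. separated}) gives $I_v(f'_v)=0$.

Finally, if $f'_v$ matches $h\otimes\overline{h'}$, then $\eta_v(\det)f'_v$ matches $\eta_v(d)^n\,eh\otimes\overline{eh'}$ by (\ref{equ. squares}). Since $\prod_{v\in\Sigma}\eta_v(d)=1$, substituting (\ref{equ. two terms}) into (\ref{equ. separated}) gives (\ref{equ. spectral}).
\end{proof}

\begin{lem}\label{lem. rank one}
Let $\tau$ be of symplectic type, with base change in $\CA$, and unramified at all nonsplit places other than $v_0$. Then the identity of Theorem \ref{thm. character} holds for the parameter of $\tau_{v_0}$.
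\end{lem}

\begin{proof}
Scale each $I_v$, $v\in\Sigma$, to be real. Interchanging $x$ and $x'$ preserves both $P$ and $\tr(x^*x')$. Hence each $S_v$ is a nonzero Hermitian form. Let $w_1,w_2,w_3\in\Sigma$ be good places different from $v_0$.

At a good place $w$, the forms $S_w$ and $S_w(e\,\cdot,e\,\cdot)$ are linearly independent. So, for some sign $\epsilon$, the form $S_w$ is nonzero on both $\CS^+\times\CS^\epsilon$ and $\CS^-\times\CS^\epsilon$. Choose $g'\in\CS^\epsilon$ and $g^\pm\in\CS^\pm$ with $S_w(g^\pm,g')=1$, and put $g=g^++g^-$. Then
$$S_w(g,g')\neq0,\qquad S_w(eg,g')=S_w(eg,eg')=0.$$
The pair $(g,g')$ kills the terms with $i=1$ in (\ref{equ. spectral}). A reversed pair at a second good place kills those with $j=1$. At the other places take any pair on which the local form is nonzero. Thus for each $v\in\Sigma$ there are vectors $g,g'$ away from $v$ such that
\begin{equation}\label{equ. extraction}
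\pair{\Lambda_\Pi(h\otimes g),\Lambda_\Pi(h'\otimes g')}=c\,S_v(h,h'),\qquad c\neq0.
\end{equation}

It follows that $S_v$ is a finite sum of forms $\pair{\ell(h),\ell'(h')}$, with $\ell,\ell'\in M(\pi)$ and $\pi\in\CL_{\varphi_v}$. The natural map $\CS_v\to\bigoplus_\pi\pi\otimes M(\pi)^*$ is onto. So there is a unique expression
$$S_v=\sum_\pi S_{v,\pi},\qquad S_{v,\pi}\in M(\pi)\otimes\overline{M(\pi)},$$
and each $S_{v,\pi}$ is a Hermitian form on $M(\pi)^*$.

For $v\neq v_0$ the packet has a single member $\pi_v$. For each choice of $\pi=\pi_{v_0}$, the corresponding component of $\Lambda_\Pi$ is a vector $\Lambda_\pi\in\bigotimes_{v\in\Sigma}M(\pi_v)$. Then (\ref{equ. spectral}) becomes an identity of forms on $\bigotimes_vM(\pi_v)^*$:
\begin{equation}\label{equ. rank one}
\Lambda_\pi\otimes\overline{\Lambda_\pi}=c_0\sum_{i,j}\bigotimes_{v\in\Sigma}S_{v,\pi_v}(e^i\,\cdot,e^j\,\cdot).
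\end{equation}
Take $\pi$ with $S_{v_0,\pi}\neq0$, and repeat the construction of (\ref{equ. extraction}) in these dual spaces, for $v=w_1$. The left side of (\ref{equ. rank one}) has rank at most one, so $S_{w_1}$ has rank one. Being Hermitian, it equals $\pm\ell\otimes\overline\ell$. Here $\ell$ and $\ell\circ e$ are linearly independent, because $w_1$ is good.

Choose $g_{w_1}\in M(\pi_{w_1})^*$ which kills $\ell\circ e$ but not $\ell$. For $v\neq v_0,w_1$ choose $g_v$ with $S_v(g_v,g_v)\neq0$. Contract both variables of (\ref{equ. rank one}) with $g=\otimes g_v$. Only the term $i=j=0$ survives, and
$$\Lambda_\pi(g)\otimes\overline{\Lambda_\pi(g)}=c\,S_{v_0,\pi}\qquad\text{for all }\pi\in\CL_{\varphi_{v_0}},$$
with $c\neq0$ independent of $\pi$. Take $\ell_{\pi,\psi}=\Lambda_\pi(g)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm. character}]
We approximate $\psi$ by parameters covered by Lemma \ref{lem. rank one}. Consider Poincar\'e series on $G(k)\bs G(\BA)$ formed with a matrix coefficient of $\sigma'$ at $u'$, arbitrary test functions at $v_0$ and $u$, and characteristic functions of hyperspecial subgroups at the other finite places. Once the support at infinity is small enough, their inner products equal those of the test functions. So the regular representation of $G(F)\times G(k_u)$ is weakly contained in the span of the corresponding automorphic representations, which are tempered by (A1).

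Hence, for $\sigma$ with parameter $\psi$, the representation $\sigma\otimes\St$ is a limit of such local components in the tempered dual. The Steinberg representation is isolated there, and convergence in the tempered dual implies convergence of the discrete inducing data. We obtain cuspidal representations $\tau_j$ of symplectic type whose parameters $\psi_j$ at $v_0$ come from $\psi$ by unitary unramified twists tending to $1$. Their base changes are cuspidal because $u'$ is split. So Lemma \ref{lem. rank one} applies to each $\tau_j$.

Normalize the distributions so that $I_{\psi_j}\to I_\psi$, by Lemma \ref{lem. I}. We have
$$I_{\psi_j}(f')=c_j\pair{\ell_j(h),\ell_j(h')}\qquad\text{for $f'$ matching }h\otimes\overline{h'},$$
with $\abs{c_j}=1$ and equivariant maps $\ell_j:\CS\to\CH_{\psi_{j,E}}$. By the construction of tempered packets, the representations $\CH_{\psi_{j,E}}$ and $\CH_\varphi$ belong to one family of unitarily induced representations. Realize them on a common space. For each $h$, the sequence $\ell_j(h)$ is bounded and stays in a finite dimensional subspace. As $\CS$ has countable dimension, a subsequence of $(c_j,\ell_j)$ converges pointwise to some $(c,\ell)$. The map $\ell:\CS\to\CH_\varphi$ is equivariant, and its components satisfy the required identity. They are not all zero, since $I_\psi\neq0$.

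Every $f$ has a match, and $\bigoplus_\pi M(\pi)\otimes\overline{M(\pi)}$ embeds in the dual of $\CS\otimes\CS$. This proves uniqueness.
\end{proof}

\section{Proof of Theorem \ref{thm. basis}}

From now on $\varphi$ is discrete. Lemma \ref{lem. I}(2), formula (\ref{equ. squares}) and the uniqueness just proved give
\begin{equation}\label{equ. twist}
\BC\,\ell_{\pi,\psi\otimes\eta}=\BC\,(\ell^+_{\pi,\psi}-\ell^-_{\pi,\psi}).
\end{equation}

\begin{lem}\label{lem. span}
Let $\pi\in\CL_\varphi$ and $\epsilon=\pm$, and let $(\ell_i)$ be an orthonormal basis of $M^\epsilon(\pi)$. There are constants $c_\psi$ such that
\begin{equation}\label{equ. identity}
\sum_i\ell_i\otimes\overline{\ell_i}=\sum_{\psi\in\CF(\varphi)}c_\psi\,\ell^\epsilon_{\pi,\psi}\otimes\overline{\ell^\epsilon_{\pi,\psi}}.
\end{equation}
Consequently the $\ell_{\pi,\psi}$ span $M(\pi)$.
\end{lem}

\begin{proof}
By the Cayley transform, $X(k)$ is dense in $X(F)$. Choose $\xi\in X(k)$ lying in $X^\epsilon$ at $v_0$. At each finite place $v\neq v_0,u$ fix a nonzero $h_v$ supported on the orbit of $\xi$. Take it to be $h^0$ almost everywhere, a matrix coefficient of $\sigma'$ at $u'$, and spherical at the other split places. At infinity take functions of $L^2$-norm $1$ whose supports shrink to $\xi$ as $j\to\infty$. The series $\Theta$ then defines maps
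$$\Theta_j:\CS^\epsilon\otimes\CS_u\longrightarrow L^2(G(k')\bs G(\BA')),$$
equivariant for $G_1=G(E)\times G(k'_u)$. Their images are tempered representations of $G_1$, by (A1).

Fix $H,H'\in\CS^\epsilon\otimes\CS_u$ and unfold $\pair{\Theta_jH,\Theta_jH'}$. The polynomial $P\in\fc(k)$ of a contributing pair $(x,x')$ lies in a fixed compact set at the finite places, and is close to $(t-1)^{2n}$ at infinity. So it equals $(t-1)^{2n}$ for large $j$. Since $G$ is anisotropic over $k'$, this forces $x=x'$. The rational points of the adelic orbit of $\xi$ form one orbit, by the Hasse--Minkowski theorem. Therefore
$$\pair{\Theta_jH,\Theta_jH'}=c\,\pair{H,H'}\qquad\text{for large }j,$$
with $c>0$ independent of $H$, $H'$ and $j$.

The corresponding matrix coefficients thus converge on $C_c^\infty(G_1)$. By temperedness they are uniformly bounded linear forms on the reduced $C^*$-algebra of $G_1$, so they converge on that algebra too. The representation $\pi_1=\pi\otimes\St\otimes\St$ is square integrable. For any compact open subgroup $K$, the algebra therefore contains the projection $q$ onto the $K$-fixed vectors of the $\pi_1$-isotypic part. Hence
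$$\lim_j\pair{q\Theta_jH,\Theta_jH'}=c\,\pair{qH,H'}.$$

Take $H=h\otimes h_u$ and $H'=h'\otimes h_u$, where $h_u$ has nonzero Steinberg component, and take $K$ small. As a form in $(h,h')$, the right side is a positive multiple of $\sum_i\ell_i\otimes\overline{\ell_i}$. For each $j$, the form on the left is a sum over those $\Pi\in\CA$ with parameter $\varphi$ at $v_0$. By Lemma \ref{lem. spectral} and Theorem \ref{thm. character}, each nonzero term is a multiple of $\ell^\epsilon_{\pi,\psi}\otimes\overline{\ell^\epsilon_{\pi,\psi}}$ for some $\psi\in\CF(\varphi)$. These tensors span a finite dimensional space, which is closed under pointwise limits. This proves (\ref{equ. identity}).

The left side of (\ref{equ. identity}) has full rank, so the $\ell^\epsilon_{\pi,\psi}$ span $M^\epsilon(\pi)$. By (\ref{equ. twist}), the $\ell_{\pi,\psi}$ span $M(\pi)$.
\end{proof}

Put $m(\varphi,\rho)=\dim M(\pi(\varphi,\rho))$ and $\hat m_\varphi(s)=\sum_\rho\rho(s)m(\varphi,\rho)$ for $s\in C_\varphi$.

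\begin{lem}\label{lem. endoscopy}
Let $s\neq\pm1$, and let $\varphi=\varphi_1\oplus\varphi_2$ be its eigenspace decomposition. Then $\hat m_\varphi(s)=\hat m_{\varphi_1}(1)\,\hat m_{\varphi_2}(1)$.
\end{lem}

\begin{proof}
For separable $P\in\fc(F)$, put $R=F[t]/(P)$, and let $R_0$ be the subalgebra fixed by $t\mapsto t^{-1}$. The polynomial $P$ is elliptic when $R/R_0$ is a product of quadratic field extensions $R_i/R_{0,i}$. Let $r(P)$ be their number. The conjugacy classes $\gamma_\lambda$ over $P$ in $G_+(F)\sqcup G_-(F)$ are indexed, through trace forms, by $\lambda\in R_0^\times/N(R^\times)\simeq\{\pm1\}^{r(P)}$. By the spin character formula, $\omega(\gamma_\lambda)=\eta(P(-1))$.

The formula of Beuzart-Plessis \cite[Theorem 3]{bp1}, summed over the two forms, reads
\begin{equation}\label{equ. multiplicity}
\dim M(\pi)=\int_{P\text{ elliptic}}\eta(P(-1))\sum_\lambda\theta_\pi(\gamma_\lambda)\ \d P.
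\end{equation}
Here $\theta_\pi$ is the character of $\pi$ multiplied by $\abs{D}_F=\abs{D}_E^{1/2}$, with $D$ the Weyl discriminant. The measure $\d P$ comes locally from the Haar probability measure of the norm one torus of $R/R_0$. The stable character $\theta_\varphi=\sum_{\pi\in\CL_\varphi}\theta_\pi$ is a function of $P$, so
\begin{equation}\label{equ. stable}
\hat m_\varphi(1)=\int_{P\text{ elliptic}}2^{r(P)}\eta(P(-1))\,\theta_\varphi(P)\ \d P.
\end{equation}

The endoscopic character identity \cite[Theorem 2.2.1]{ar} is
$$\sum_\rho\rho(s)\theta_{\pi(\varphi,\rho)}(\gamma_\lambda)
=\sum_{P=P_1P_2}\Delta(P_1,P_2;\lambda)\,\theta_{\varphi_1}(P_1)\theta_{\varphi_2}(P_2),$$
summed over the factorizations over $E$ into monic reciprocal polynomials of degrees $\dim\varphi_1$ and $\dim\varphi_2$. By \cite[\S1.10]{wa3}, $\Delta$ is the product of the norm residue symbols of $\lambda\mu$ over those field factors of $R_0\otimes E$ which belong to $P_2$. Here
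$$\mu\in F^\times\cdot P'(t)P(-1)t^{1-n}(t+1)(t-1)^{-1}$$
is an element of $R_0^\times$ independent of $\lambda$.

The field $R_{0,i}$ gives one or two factors over $E$. If none of them belongs to $P_2$, it contributes $1$ to $\Delta$. If all of them do, it contributes $\sgn_{R_i/R_{0,i}}((\lambda_i\mu_i)^2)=1$, by functoriality of the norm residue symbol. If exactly one of two does, it contributes $\sgn_{R_i/R_{0,i}}(\lambda_i\mu_i)$, whose sum over $\lambda_i$ is zero. Hence
$$\sum_\lambda\Delta(P_1,P_2;\lambda)=
\begin{cases}2^{r(P_1)+r(P_2)}&\text{if }P_1,P_2\in F[t],\\0&\text{otherwise.}\end{cases}$$
Insert this into (\ref{equ. multiplicity}). The map $(P_1,P_2)\mapsto P_1P_2$ locally preserves measures, so the result is the product of the integrals (\ref{equ. stable}) for $\varphi_1$ and $\varphi_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm. basis}]
By Lemma \ref{lem. span}, $m(\varphi,\rho)\leq\abs{\CF(\varphi)}$. This settles the case $\CF(\varphi)=\emptyset$. Otherwise let $m_0(\rho)$ be $2^a$ if $\rho$ is trivial on $C_\psi$, and $0$ if not. Since the $\ell_{\pi,\psi}$ span $M(\pi)$, the first two assertions amount to $m(\varphi,\rho)=m_0(\rho)$. We prove this by induction on $n$.

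The Fourier transform of $m_0$ is $2^{a+b}$ times the characteristic function of $C_\psi$. Let $s\neq\pm1$. If $s\in C_\psi$, then both $\varphi_1$ and $\varphi_2$ extend to parameters over $F$, and $\hat m_\varphi(s)=2^{a+b}$ by Lemma \ref{lem. endoscopy} and induction. If $s\notin C_\psi$, then $\varphi_1$ is not Galois invariant, and $\hat m_\varphi(s)=0$. The two Fourier transforms therefore agree away from the identity of $C_\varphi/\{\pm1\}$. Thus
$$m(\varphi,\rho)=m_0(\rho)+\kappa$$
for an integer $\kappa$ independent of $\rho$. The upper bound at $\rho=1$ gives $\kappa\leq0$. For the opposite inequality there are three cases.
\begin{itemize}
\item If $a+b\geq2$, some $\rho$ has $m_0(\rho)=0$, so $\kappa\geq0$.
\item If $(a,b)=(1,0)$, which includes $n=1$, the packet has one member $\pi$. By Lemma \ref{lem. I}(1) and Theorem \ref{thm. character}, the spherical characters of $\ell_{\pi,\psi}$ and $\ell_{\pi,\psi\otimes\eta}$ are linearly independent. So $\dim M(\pi)\geq2$ and $\kappa\geq0$.
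\item If $(a,b)=(0,1)$, all multiplicities equal $1+\kappa$. They are not all zero by Theorem \ref{thm. character}, so $\kappa\geq0$.
\end{itemize}
This proves the first two assertions.

In the third assertion, proportionality is (\ref{equ. twist}). For orthogonality we may assume $a\geq1$ and $M(\pi)\neq0$. By the second assertion and (\ref{equ. twist}), the $\ell^\epsilon_{\pi,\psi}$, with $\psi$ taken up to twist by $\eta$, form a basis of $M^\epsilon(\pi)$. The matrix of the left side of (\ref{equ. identity}) in any basis is the inverse transpose of the Gram matrix of that basis. By (\ref{equ. identity}) it is diagonal in our basis, which is therefore orthogonal.
\end{proof}

\end{document}
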